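\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{enumitem}

\newtheorem{Def}{Definition}[section]
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Theo}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Koro}[Def]{Corollary}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rHom}{\operatorname{RHom}}
\newcommand{\rEnd}{\operatorname{REnd}}
\newcommand{\bE}{\overline{\operatorname{End}}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\Db}[1]{\mathcal{D}^{\rm b}(#1)}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}

\title{A characteristic free classification of derived tame quasi-hereditary algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

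\begin{document}
\maketitle

\begin{abstract}
Skew-gentle algebras are derived tame. We prove a converse for all quasi-hereditary algebras, and more generally for all algebras whose derived category has a full exceptional sequence. An indecomposable derived tame algebra of this kind is derived equivalent to a graded skew-gentle algebra, to a hereditary algebra of type $\mathbb E$ or $\widetilde{\mathbb E}$, or to a tubular algebra. The proof works over every algebraically closed field, including those of characteristic two. For these algebras it follows that (1) derived tameness is detected on exceptional pairs and triples; (2) derived tameness forces the Euler form to be non-negative; (3) the list of Br\"ustle and Geiss for tree algebras remains complete whenever the first Hochschild cohomology vanishes.
\end{abstract}

\section{Introduction}

Skew-gentle algebras go back to Geiss and de la Pe\~na \cite{GP}. They are derived tame \cite{BMM, BuD}, and the description of their indecomposable complexes extends to the graded case \cite{QZZ}. Graded skew-gentle algebras also describe Fukaya categories of orbifold surfaces \cite{BSW, BW}. They are often studied as skew group algebras, which excludes characteristic two. Chen \cite{Chen} showed that their main homological properties can be obtained in every characteristic, by using recollements instead.

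Every finite dimensional algebra over an algebraically closed field is derived tame or derived wild \cite{BD}. Apart from skew-gentle algebras, the classical derived tame examples are the hereditary algebras of types $\mathbb E$ and $\widetilde{\mathbb E}$ and the tubular algebras \cite{HR}. A basic question is whether there are essentially different ones. Classifications are known for derived discrete algebras \cite{Vo}, for algebras whose quiver is a tree \cite{Br, Ge}, for algebras with at most two simple modules \cite{BDF}, and for Nakayama algebras \cite{BGV}. As far as we know, the question has been open even for algebras whose quiver has no oriented cycles.

We answer it for all algebras whose derived category has a full exceptional sequence. These include the quasi-hereditary algebras, and hence the algebras without oriented cycles and those of global dimension at most two. Let $k$ be an algebraically closed field of any characteristic. Call an exceptional triple $(E_1,E_2,E_3)$ {\em cuspidal} if $\dim\Hom^*(E_1,E_2)=2$ and the graded Kronecker module $\Hom^*(E_1\oplus E_2,E_3)$ is indecomposable of dimension vector $(2,2)$.

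\begin{Theo}\label{main}
Let $A$ be an indecomposable finite dimensional $k$-algebra such that $\Db{A}$ has a full exceptional sequence. The following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item $A$ is derived tame.
\item Every exceptional pair $(E,E')$ in $\Db A$ has $\dim\Hom^*(E,E')\leqslant 2$, and no exceptional triple is cuspidal.
\item $\Db A$ is equivalent to one of the following categories:
\begin{enumerate}[label=(c\arabic*)]
\item the perfect derived category of a graded skew-gentle algebra;
\item the bounded derived category of a quiver of type $\mathbb E_6$, $\mathbb E_7$ or $\mathbb E_8$;
\item the bounded derived category of a weighted projective line of weight type $(2,3,3)$, $(2,3,4)$, $(2,3,5)$, $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$.
\end{enumerate}
\end{enumerate}
\end{Theo}

The implication $(c)\Rightarrow(a)$ is known. The main work is $(b)\Rightarrow(c)$. It is organized around {\em Kronecker pairs}, that is, exceptional pairs with a two-dimensional graded morphism space.
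\begin{itemize}
\item The rest of the category is attached to a Kronecker pair at finitely many points of $\mathbb P^1$. Each point gives a functor whose values on exceptional objects have dimension at most one.
\item Such a functor turns an exceptional sequence into a sequence of transpositions. Hurwitz moves bring this sequence to a normal form, from which a skew-gentle algebra can be read off.
\item If some Kronecker pair has at most two points of attachment, the category is a deformation of a skew-gentle one, and we show that it is again skew-gentle. Otherwise it comes from a Dynkin quiver or a weighted projective line.
\end{itemize}

The link between exceptional sequences over gentle algebras and the Hurwitz action is due to Chang, Haiden and Schroll \cite{CHS}. The idea that orbifold points arise by deformation is due to Barmeier, Schroll and Wang, see \cite{BW}. In those papers the surface is given, whereas here its combinatorics has to be recovered from tameness. No double cover is used, so characteristic two needs no separate treatment.

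\begin{Koro}\label{coro}
Let $A$ be an indecomposable derived tame quasi-hereditary algebra.
\begin{enumerate}[label=(\alph*)]
\item If $A$ has more than ten simple modules, it is derived equivalent to a graded skew-gentle algebra.
\item The Euler form of $A$ is non-negative, and its Coxeter polynomial is a product of cyclotomic polynomials.
\item If ${\rm HH}^1(A)=0$, then $A$ is derived equivalent to a hereditary algebra of type $\mathbb E$ or $\widetilde{\mathbb E}$, to a tubular algebra, or to the incidence algebra of a semichain.
\end{enumerate}
\end{Koro}

A semichain is an ordinal sum of antichains with at most two elements. Part $(c)$ applies to all strongly simply connected algebras. For tree algebras it is due to Br\"ustle \cite{Br} and Geiss \cite{Ge}.

We do not classify the derived tame algebras without a full exceptional sequence. For them the proof gives the following.

\begin{Koro}\label{coro2}
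Let $A$ be any derived tame algebra. Every exceptional sequence in $\Db A$ generates a product of categories listed in Theorem \ref{main} $(c)$.
\end{Koro}

Section 2 fixes notation and collects the results that we quote. Section 3 describes graded skew-gentle algebras by matrices and gives criteria to recognize them. The theorem and its corollaries are proved in Section 4.

\section{Notation and definitions}

Triangulated categories are $k$-linear and come with a dg enhancement, and equivalences are induced by dg bimodules. We write $D$ for the $k$-dual and $\Hom^*(X,Y)=\bigoplus_i\Hom(X,Y[i])$. For a graded algebra $\Lambda$, let $\tw\Lambda$ be the category of twisted complexes of finitely generated graded projective right modules. If it has a full exceptional sequence, it is the whole perfect derived category of $\Lambda$.

\subsection{Exceptional sequences}

A sequence $(E_1,\dots,E_n)$ is {\em exceptional} if $\End^*(E_i)=k$ and if, for $i<j$, the space $\Hom^*(E_i,E_j)$ is finite dimensional and $\Hom^*(E_j,E_i)=0$. It is {\em full} if it generates the category. For $i<j$ we put
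$$h(E_i,E_j)=h(E_j,E_i)=\dim\Hom^*(E_i,E_j).$$
The category generated by the sequence is indecomposable if and only if the relation $h\neq0$ connects all members.

We recall mutations \cite{Bo}. Let $(X,\mathbf B)$ be an exceptional sequence and let $\cB$ be generated by the subsequence $\mathbf B$. There is a triangle
$$X'\lra X\lra X_{\cB}\lra X'[1]$$
with $X_\cB\in\cB$ and $(\mathbf B,X')$ exceptional. On $\cB$ we have
$$\rHom(X,-)\cong\rHom(X_\cB,-),\qquad \rHom(-,X')\cong\rHom(-,X_\cB[-1]).$$
We say that each of $X$ and $X'$ is obtained from the other by {\em passing through} $\mathbf B$. We call $X_\cB$, up to shift, their {\em shadow}. Passing two objects through $\mathbf B$ preserves the morphisms between them. A {\em mutation} passes a member through one of its neighbours.

Given a category with a full exceptional sequence, we fix one such sequence. A sequence is {\em reachable} if it is a subsequence of one obtained from the fixed sequence by mutations and shifts. A reachable sequence can be moved, unchanged, to either end of a full one. Hence mutations of reachable sequences are reachable. In the derived category of a quiver without oriented cycles, all exceptional sequences are reachable \cite{CB}.

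\subsection{Functors and gluing}

By a {\em functor on} $\cC$ we mean a dg functor $F$ to complexes of vector spaces with finite dimensional total cohomology, taken up to quasi-isomorphism. We write $\dim F(X)$ for the dimension of this cohomology. If $\cC$ has a full exceptional sequence, then $F\cong D\rHom(-,U)$ for an object $U$. For $F\neq0$ we put
$$\bE(F)=\End^*(F)/k\cdot{\rm id}.$$

We write $\cC=\langle\cB_1,\cB_2\rangle$ if $\cB_1$ and $\cB_2$ generate $\cC$ and $\Hom^*(\cB_2,\cB_1)=0$. Then $\cC$ is determined by $\cB_1$, $\cB_2$ and the bimodule $\mathcal M=\rHom(\cB_1,\cB_2)$, see \cite[Section 4]{KL}. As for modules over a triangular matrix algebra, a functor $F$ is determined by its restrictions $F_1,F_2$ and the bimodule map $\mathcal M\ra\Hom_k(F_1,F_2)$, and there is a triangle
\begin{equation}\label{end}
\rEnd(F)\lra\rEnd(F_1)\oplus\rEnd(F_2)\lra\rHom(\mathcal M,\Hom_k(F_1,F_2))\lra .
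\end{equation}
In particular, a functor on one factor can be extended by zero to the other, and this does not change its endomorphisms.

\subsection{Derived tame algebras}

Following \cite{GK}, an algebra $A$ is {\em derived tame} if the following holds for every cohomology dimension vector. There are finitely many bounded complexes $C_i$ of $R$-$A$-bimodules, free of finite rank over a localization $R=k[t]_f$, such that every indecomposable object of $\Db A$ with this dimension vector is isomorphic to some $S\otimes_RC_i$ with $S$ a simple $R$-module.

\begin{Lem}\label{param}
Let $A$ be derived tame and $X,Y\in\Db A$. There is a constant $c$ with the following property. For every $a\geqslant1$, every affine subspace $W\subseteq\Hom(X^a,Y^a)$ has a non-empty constructible subset of codimension at most $ca$ whose elements have isomorphic cones.
\end{Lem}

\begin{proof}
Let $c=\dim H^*(X\oplus Y)$. Each cone has at most $ca$ indecomposable summands, and only finitely many dimension vectors occur. So there are finitely many algebraic families of complexes, over varieties $T_j$ of dimension at most $ca$, which contain all the cones. Represent $X$ and $Y$ by projective resolutions truncated far to the left. Then an isomorphism from a cone to a member of one of these families is given by a chain map. Hence the set of $(f,t)\in W\times T_j$ such that the cone of $f$ is isomorphic to the member at $t$ is constructible. These sets cover $W$, so one of them has dimension at least $\dim W$. One of its fibres over $T_j$ is the required subset.
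\end{proof}

\subsection{Hurwitz moves}

We identify a transposition $(v\,w)$ of a finite set with the edge $vw$. A {\em Hurwitz move} replaces adjacent transpositions $(s,t)$ by $(sts,s)$ or $(t,tst)$. Kluitmann's theorem \cite{Kl} states that two sequences of transpositions which generate the symmetric group, and have the same length and the same product, are related by Hurwitz moves.

A {\em broom} at a vertex $u$ is a sequence of edges
$$\underbrace{uw_1,\dots,uw_1}_{a},\ w_1w_2,\ w_2w_3,\ \dots,\ w_{l-1}w_l$$
with $u,w_1,\dots,w_l$ distinct and $a,l\geqslant1$, where $l=1$ if $a$ is odd. The first $a$ edges form its {\em block}, the others form its {\em tail}, and $w_1$ is its {\em head}.

\begin{Lem}\label{hurwitz}
Let a sequence of edges form a connected graph, and let $u\neq v$ be vertices. Hurwitz moves transform it into a concatenation of brooms at $u$, any two of which share only the vertex $u$, and one of which has head $v$.
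\end{Lem}

\begin{proof}
Suppose there are $m$ vertices and the product has $r$ cycles, fixed points included. Write the cycle through $u$ as a product of single edges at $u$. Write every other cycle as the product of a broom with $a=2$; its head can be any element of the cycle. This uses $m+r-2$ edges. By the Riemann--Hurwitz formula, the given length is $m+r-2+2g$ with $g\geqslant0$. Add $2g$ edges to one block and apply Kluitmann's theorem.
\end{proof}

\section{Skew-gentle algebras}

We use the description of skew-gentle algebras by matrices from \cite{BuD}. Take finitely many finite chains $I_v$. Partition their disjoint union into pairs and singletons, and declare some singletons {\em special}. For each element $i$, let $V_i$ be a graded space concentrated in one degree, equal to $k^2$ if $i$ is special and to $k$ otherwise. Put $V_v=\bigoplus_{i\in I_v}V_i$. Let
$$\Lambda\subseteq\prod_v\End_k(V_v)$$
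be spanned by the spaces $\Hom_k(V_i,V_j)$, for $i<j$ in one chain, and by the following idempotents:
\begin{itemize}
\item $1_{V_i}+1_{V_j}$ for each pair $\{i,j\}$;
\item $1_{V_i}$ for each singleton that is not special;
\item the two diagonal matrix units of $\End_k(V_i)$ for each special $i$.
\end{itemize}

This is a graded skew-gentle algebra. Its vertices are the parts of the partition, and its arrows correspond to consecutive elements of a chain. At a special vertex, take the special loop ${\rm diag}(1,0)$, let the incoming arrow have image $k(1,1)$, and let the outgoing arrow have kernel $k(1,1)$. This gives the presentation used in \cite{Chen}, in every characteristic.

The functors $F_v=-\otimes_\Lambda V_v$ on $\tw\Lambda$ are the {\em chain functors}. A category with some given functors is {\em standard} if it is equivalent to some $\tw\Lambda$ in such a way that these functors become the functors of distinct chains. Two exceptional objects with $h=0$, with a functor of dimension one on both, are a {\em twin pair}. This is the standard category of a single special element.

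We call $(\cC,F)$ the {\em wedge} of $(\cB_1,F_1)$ and $(\cB_2,F_2)$ if $\cC=\langle\cB_1,\cB_2\rangle$, the $F_i\neq0$ are the restrictions of $F$, and $\mathcal M\ra\Hom_k(F_1,F_2)$ is a quasi-isomorphism.

\begin{Lem}\label{recog}
\begin{enumerate}[label=(\alph*)]
\item Let $F_1,\dots,F_r$ be functors on a category with a full exceptional sequence. Suppose that on each member one or two of them have dimension one and the others vanish. Suppose also that
$$\rHom(X,Y)\lra\bigoplus_j\Hom_k(F_jX,F_jY)$$
is a quasi-isomorphism whenever $X$ precedes $Y$. Then the category with these functors is standard.
\item A wedge of standard pairs $(\cB_i,F_i)$ is standard. The other chain functors of the $\cB_i$, extended by zero, are chain functors of the wedge.
\item For a wedge of two categories with full exceptional sequences, there is a natural isomorphism $\bE(F)\cong\bE(F_1)\otimes\bE(F_2)[-1]$.
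\end{enumerate}
\end{Lem}

\begin{proof}
$(a)$ Pass to the quasi-equivalent dg subcategory on the members which has only scalar endomorphisms and no backward morphisms. The displayed maps identify it with the directed category whose morphism complexes are the right hand sides. Now replace each $F_jX$ by its cohomology, which is a direct summand of it.

$(b)$ Concatenate the chains of $F_1$ and $F_2$. The resulting algebra has the same factors, gluing bimodule and functor as the wedge.

$(c)$ The third term of (\ref{end}) is $\rEnd(F_1)\otimes\rEnd(F_2)$, and the map to it is $(f,g)\mapsto f\otimes1-1\otimes g$.
\end{proof}

\begin{Lem}\label{chainmin}
If $X\in\tw\Lambda$ is exceptional, then $\dim F_v(X)\leqslant1$ for every chain functor $F_v$.
\end{Lem}

\begin{proof}
Let $\Lambda^\perp$ be the orthogonal of $\Lambda$ for the supertrace form on $\prod_v\End_k(V_v)$. Its elements are block triangular. Their diagonal blocks are $(c,\pm c)$ at a pair, with a sign depending only on the pair, antidiagonal at a special singleton, and zero at the other singletons. Hence $\Lambda^\perp\Lambda^\perp\subseteq\Lambda$.

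The endomorphism complex $B$ of $X$ is a dg subalgebra of $S=\prod_v\End_k(F_vX)$. It consists of matrices with entries in $\Lambda$, and the subcomplex $B^\perp$ consists of the corresponding matrices with entries in $\Lambda^\perp$. So $B^\perp B^\perp\subseteq B$. We have $S/B^\perp\cong DB$ and $H^*(B)=k$. Therefore the image of $H^*(B^\perp)$ in $H^*(S)=\prod_v\End_k(H^*F_vX)$ consists of all elements of supertrace zero. The product of any two such elements is thus a scalar. If $\dim F_v(X)\geqslant2$, the matrix units $e_{12}$ and $e_{21}$ contradict this.
\end{proof}

Let $\Gamma_b$ be the algebra of two chains of length $b$ whose $i$-th elements are paired, with any grading. Its projectives form an exceptional sequence $(E_1,\dots,E_b)$. It has arrows $x_i,y_i:E_i\ra E_{i+1}$, and all mixed products of $x$'s and $y$'s vanish. Let $F=D\rHom(-,U)$ and $G=D\rHom(-,N)$ be the chain functors on which the $x_i$, respectively the $y_i$, act invertibly.

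\begin{Lem}\label{gamma}
\begin{enumerate}[label=(\alph*)]
\item If $b$ is odd, then $U$ and $N$ are exceptional. The spaces $\Hom^*(U,N)$ and $\Hom^*(N,U)$ are one-dimensional, and their degrees add up to $2b-2$.
\item If $b$ is even, then $\Hom^*(U,N)=0$. The spaces $\bE(F)$ and $\bE(G)$ are one-dimensional, and their degrees add up to $2b-2$. The automorphism $y_{b-1}\mapsto ty_{b-1}$ acts on $\bE(F)$ by $t^{\pm1}$.
\end{enumerate}
\end{Lem}

\begin{proof}
Omitting shifts, $U$ has the projective resolution
\begin{equation}\label{res}
E_1\lra\cdots\lra E_{b-2}\stackrel{x}\lra E_{b-1}\stackrel{y}\lra E_b
\end{equation}
with alternating arrows. The resolution of $N$ uses the complementary arrows. Applying $\Hom(-,U)$ or $\Hom(-,N)$ gives a complex of $b$ one-dimensional spaces whose differentials are alternately zero and invertible. This gives the dimensions. All classes other than the identities sit at the term $E_1$, which gives the action of the automorphism. Each such class has degree $b-1$ plus a contribution from the grading. In both sums these contributions cancel, since the two resolutions together use every arrow once, as do the two modules.
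\end{proof}

\begin{Lem}\label{twisted}
Let $\cB=\langle\tw\Gamma_b,E\rangle$ with $E$ exceptional, and let $M\in\tw\Gamma_b$ represent $\rHom(-,E)$. Suppose that $F$ extends to $\cB$ with $F(E)=k$, and that the induced map $M\ra U$ is non-zero and lies in a triangle
$$N\lra M\lra U\stackrel{\theta}\lra N[1].$$
Then $(\cB,F)$ is standard. If $\theta=0$, its algebra is $\Gamma_{b+1}$. If $\theta\neq0$, its quiver has an oriented cycle of length two on ordinary vertices, and $\bE(F)$ is one-dimensional of positive degree.
\end{Lem}

In the second case we call $(\cB,F)$ a {\em twisted block}.

\begin{proof}
If $\theta=0$, then $M=U\oplus N$, which is the gluing datum of $\Gamma_{b+1}$. Let $\theta\neq0$. Then $b$ is odd by Lemma \ref{gamma}, and $b\geqslant3$ since $M\neq0$. Moreover $\Hom^*(U,M)=0$, so $U$ and $E$ form a twin pair.

Let $L_i$ be the cone of $y_i$, and let $\cL$ be generated by $L_1,\dots,L_{b-1}$. By (\ref{res}), $U$ is an iterated extension of shifts of $E_1,L_2,L_4,\dots,L_{b-1}$. So $\cL$, $U$ and $E$ generate $\cB$. The first arrow in (\ref{res}) is $x_1$. Hence $\Hom^*(U,E_i)$ is one-dimensional, spanned by the path of $y$'s from $E_1$ to $E_i$. It follows that $\Hom^*(U,\cL)=0$. Also $\Hom^*(\cL,N)=0$. Thus $(\cB,F)$ is the wedge of $(\cL,F)$ and the twin pair.

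The endomorphism complex of $\bigoplus L_i$ is the direct sum of two complexes. The first is spanned by the components that are non-trivial paths of $x$'s, and has zero differential. The second is spanned by trivial paths and paths of $y$'s, and computes extensions between simple modules of a linearly oriented quiver. Its cohomology has as a basis the identities and the maps $\vartheta_i:L_{i+1}\ra L_i$ given by the identity of $E_{i+1}$. We have $\vartheta_{i-1}\vartheta_i=0$. So the first complex, the identities and the $\vartheta_i$ span a quasi-isomorphic subalgebra with zero differential.

Let $p_i,q_i$ be the basis of $F(L_i)$ coming from $E_i,E_{i+1}$. The subalgebra acts faithfully on $\bigoplus F(L_i)$, and $\vartheta_i(p_{i+1})=q_i$. It is the algebra of the chain
$$p_1<p_2<q_1<p_3<q_2<\dots<p_{b-1}<q_{b-2}<q_{b-1}$$
with pairs $\{p_i,q_i\}$. So $(\cB,F)$ is standard by Lemma \ref{recog} $(b)$, and $p_1<p_2<q_1$ gives the cycle.

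Finally, (\ref{end}) applied to $\langle\tw\Gamma_b,E\rangle$ gives $\bE(F)\cong\Hom^*(N,U)[-1]$. Since $\theta$ has degree one, this space has degree $2b-2>0$ by Lemma \ref{gamma} $(a)$.
\end{proof}

\section{Main results}

We call a category {\em moderate} if it has a full exceptional sequence and satisfies condition $(b)$ of Theorem \ref{main}. This property passes to subcategories generated by exceptional sequences.

Let $(E_1,E_2)$ be a Kronecker pair. The category $\cK$ that it generates is the derived category of a graded Kronecker algebra. Since this algebra is hereditary, objects of $\cK$ are determined by their cohomology modules, and every graded module map is induced by a morphism in $\cK$. A {\em point} of the pair is a homogeneous line $\lambda\subseteq\Hom^*(E_1,E_2)$. The points form a projective line if $\Hom^*(E_1,E_2)$ lies in one degree. Otherwise there are exactly two points.

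A module, or a functor on $\cK$, is {\em thin at} $\lambda$ if it has dimension vector $(1,1)$ and the arrows annihilating it are those in $\lambda$. The cone $R_\lambda$ of $\lambda\otimes E_1\ra E_2$ is thin at $\lambda$, and so is $\rHom(R_\lambda,-)$. For a functor $F$ that is thin at $\mu$, we have
\begin{equation}\label{thin}
\dim F(R_\lambda)=2\ \text{ if }\lambda=\mu,\qquad F(R_\lambda)=0\ \text{ otherwise}.
\end{equation}

\begin{Prop}\label{tamemod}
If $A$ is derived tame, then $\Db A$ satisfies condition $(b)$ of Theorem \ref{main}.
\end{Prop}

\begin{proof}
If $\Hom^*(Y,X)=0$, the cone of a map $X\ra Y$ determines the map up to automorphisms of $X$ and $Y$.

Suppose that $(E,E')$ is exceptional with $h(E,E')\geqslant3$. Put $X=\bigoplus_{i=1}^nE[i]$ and $Y=\bigoplus_{i=1}^nE'[i]$. For large $n$ we have $\dim\Hom(X,Y)>2n=\dim\End X+\dim\End Y$. So all orbits in $\Hom(X^a,Y^a)$ have codimension at least $a^2$. This contradicts Lemma \ref{param}.

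Suppose that $(E_1,E_2,E_3)$ is cuspidal. There is a homogeneous basis $x,y$ of $\Hom^*(E_1,E_2)$ such that, on the shadow of $E_3$, the arrow $x$ is invertible and $\epsilon=x^{-1}y$ is nilpotent. Let $d$ be the degree of $\epsilon$. Kronecker modules with $x$ invertible are graded $k[\epsilon]$-modules, and the shadow is $k[\epsilon]/(\epsilon^2)$. Passing $E_3$ through the pair, we get an object $E$ with $\Hom^*(\cK,E)=0$ and natural surjections $\Hom^*(E,Y)\ra\ker(\epsilon^2|Y)$ for these modules $Y$.

We now use a dimension count familiar from actions of Borel subgroups, compare \cite{PR}. Let $Y=\bigoplus_{i=1}^{10}k[\epsilon]/(\epsilon^{2i})$, graded so that the element $z_i=\epsilon^{2i-2}$ of the $i$-th summand has degree $\lceil i/2\rceil d$. For $1\leqslant s\leqslant5$, let $Z_s\subseteq Y^a$ be spanned by the copies of $z_{2s-1}$ and $z_{2s}$. Put $Z=\bigoplus Z_s$, so that $\ker(\epsilon^2|Y^a)=Z\oplus\epsilon Z$. For
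$$\phi\in\bigoplus_{s=1}^4\Hom_k(Z_{s+1},Z_s),$$
lift $z\mapsto z+\epsilon\phi(z)$ to a map $f_\phi:Z\otimes E\ra Y^a$, affinely in $\phi$. These maps form an affine space of dimension $16a^2$.

An automorphism of $Y^a$ acts on $Z\oplus\epsilon Z$ as $g_0+\epsilon g_1$, where $g_0$ and $g_1$ send copies of $z_i$ to combinations of copies of $z_j$ with $j\geqslant i$. If $f_\phi$ and $f_{\phi'}$ have isomorphic cones, then $\phi'g_0=g_0\phi+g_1$ for some such automorphism. The components $Z_{s+1}\ra Z_s$ of this equation show that $\phi$ and $\phi'$ are conjugate under the five diagonal blocks of $g_0$. Each block lies in a group of dimension $3a^2$. So every set of maps $f_\phi$ with isomorphic cones has codimension at least $a^2$. This again contradicts Lemma \ref{param}.
\end{proof}

From now on, categories with a full exceptional sequence are assumed to be moderate, except for the auxiliary categories $\cD_t$ below. On $K_0/2K_0$ we use the alternating form $(\alpha,\beta)=\chi(\alpha,\beta)+\chi(\beta,\alpha)$. On two members of an exceptional sequence it equals $h$ modulo two.

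\begin{Lem}\label{kron}
Let $(E_1,E_2)$ be a reachable Kronecker pair.
\begin{enumerate}[label=(\alph*)]
\item If a functor has bounded dimension on the reachable objects of $\cK$, then each summand of its restriction to $\cK$ has the same dimension on $E_1$ and $E_2$.
\item Let $X$ precede or follow the pair in an exceptional sequence. Then its shadow is a direct sum of shifts of the $R_\lambda$, one for each $\lambda$ in a set $P(X)$ of at most two distinct points.
\item The class $[E_1]+[E_2]=[R_\lambda]$ lies in the radical of $K_0/2K_0$. For any other member $X$ of a reachable sequence containing $E_1$ and $E_2$, we have $h(X,E_1)=h(X,E_2)$.
\end{enumerate}
\end{Lem}

\begin{proof}
$(a)$ The graded preprojective modules are reachable. The $n$-th one is the cone of a map from $n$ shifted copies of $E_1$ to $n+1$ shifted copies of $E_2$. A summand with dimensions $(d_1,d_2)$ has dimension at least $|(n+1)d_2-nd_1|$ on it.

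$(b)$ We may assume that $X$ follows the pair. The functor $D\rHom(-,X)$ has dimension at most two on exceptional objects of $\cK$. By $(a)$, and since the triple is not cuspidal, the shadow is a sum of at most two thin modules. Suppose that there are two, at the same point $\lambda$. Then $(E_2,X)$ is a Kronecker pair, and all of $\Hom^*(E_2,X)$ annihilates $\lambda$. So the restriction of $\rHom(E_1,-)$ to this pair has a summand with dimensions $(1,0)$. This is impossible, by the argument for $(a)$.

$(c)$ Move the pair to the end of a full sequence. By $(b)$, $[E_1]+[E_2]$ is orthogonal to all its members. This proves the first claim. It follows that $h(X,E_1)$ and $h(X,E_2)$ have the same parity, and both are at most two. If one of them is zero, we can arrange that $X$ does not lie between $E_1$ and $E_2$, and $(b)$ applies.
\end{proof}

A functor $F$ is {\em minuscule} if $\dim F(X)\leqslant1$ for every reachable object $X$.

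\begin{Lem}\label{min}
Let $F$ be a minuscule functor on $\cC$.
\begin{enumerate}[label=(\alph*)]
\item On a reachable Kronecker pair, $F$ is zero or thin.
\item Let $(X,Y)$ be reachable, with $F(X)$, $F(Y)$ and $h(X,Y)$ non-zero. Then $F$ is non-zero on $\Hom^*(X,Y)$.
\item If $F$ is non-zero on each indecomposable factor of $\cC$, then there is a reachable full sequence such that $F$ is non-zero on all its members.
\end{enumerate}
\end{Lem}

\begin{proof}
Part $(a)$ follows from Lemma \ref{kron} $(a)$. If $(b)$ failed, $F$ would have dimension $h(X,Y)+1$ on the cone of $\Hom^*(X,Y)\otimes X\ra Y$.

For $(c)$, divide the members of a full sequence into two types, according to whether $F$ vanishes on them. If both types occur, choose members $X,Y$ of different types with $h(X,Y)\neq0$, at minimal distance. By minimality, exchanges of orthogonal neighbours make them adjacent. By $(a)$ we have $h(X,Y)=1$. Pass the one on which $F$ vanishes through the other. This increases the number of members on which $F$ is non-zero.
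\end{proof}

A {\em graph} on $\cC$ is a linear map $\rho:K_0/2K_0\ra\mathbb F_2^m$ which takes our form to the dot product, and takes each member of a reachable full sequence to a vector $e_v+e_w$ with $v\neq w$. We regard this member as the edge $vw$. Mutations act on edges as Hurwitz moves. So every reachable object is an edge, and connectedness of the graph does not depend on the sequence.

A {\em functor at the vertex} $u$ is a minuscule functor which is non-zero exactly on the reachable objects incident to $u$. By parity, it suffices to check the incidence condition on one full sequence.

Suppose the graph is connected and there is a functor at $u$. For a reachable Kronecker pair $(X,Y)$, the vector $\rho X+\rho Y$ is orthogonal to all edges by Lemma \ref{kron} $(c)$, and it vanishes at $u$ by Lemma \ref{min} $(a)$. So it is zero. Hence, in a reachable sequence,
\begin{equation}\label{count}
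h(X,Y)\text{ is the number of common ends of }X\text{ and }Y\text{, unless they are parallel.}
\end{equation}
For parallel edges, $h$ is $0$ or $2$.

A broom is called {\em gentle} if the category it generates is standard, with the members as projectives and with chains given by the edges at $u$, at the head, and at the inner vertices of the tail. Its block then generates some $\tw\Gamma_a$.

\begin{Prop}\label{pointed}
Let $\cC$ be indecomposable or a twin pair. Suppose it has a connected graph and a functor $F$ at $u$. Then $(\cC,F)$ is an iterated wedge of brooms, each of which is a twin pair, a twisted block or gentle. In particular, $(\cC,F)$ is standard.

Suppose in addition that $F'$ is a functor at $v\neq u$, and that any two edges $uv$ of a reachable sequence form a Kronecker pair on which $F$ and $F'$ are thin at different points. Then we can arrange that $v$ is the head of a gentle broom and $F'$ is the corresponding chain functor.
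\end{Prop}

\begin{proof}
We may assume that $\cC$ is indecomposable. Bring a full sequence to the form of Lemma \ref{hurwitz}. By (\ref{count}) and Lemma \ref{min} $(b)$, $(\cC,F)$ is the wedge of its brooms. So by Lemma \ref{recog} $(b)$ it suffices to treat one broom. Let its block be $(E_1,\dots,E_a)$ and its tail be $(T_1,T_2,\dots)$. By Lemma \ref{kron} $(c)$, the block splits into classes, with $h=2$ within each class and $h=0$ between classes.

{\em Case 1: there are at least two classes.} There is no tail. Otherwise, passing $T_1$ through two orthogonal members of the block would give an object on which $F$ has dimension two. Since $\cC$ is indecomposable, there is an edge $X$ at $u$ in another broom. By the wedge property, $P(X)$ consists of the point at which $F$ is thin, for every Kronecker pair in the block.

Suppose that $a\geqslant3$. Then the block contains three orthogonal members, or a Kronecker pair and a member orthogonal to it. By (\ref{thin}), $F$ has dimension three on the shadow of $X$ in these three members. Passing $X$ through them gives an object on which $F$ has dimension at least two, which is impossible. So the broom is a twin pair.

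{\em Case 2: there is one class, and either there is a tail or $F'$ is given and the head is $v$.} Put $G=F'$ in the latter situation, and $G=D\rHom(-,T_1)$ otherwise. On each pair in the block, $F$ and $G$ are thin at different points. For $G=F'$ this is assumed. In the other case, equal points would give an object on which $F$ has dimension two, by passing $T_1$ through the pair. Now Lemma \ref{recog} $(a)$ applies to $F$, $G$ and the functors $D\rHom(-,T_j)$ with $j\geqslant2$, by (\ref{count}) and Lemma \ref{min} $(b)$. So the broom is gentle.

{\em Case 3: there is one class, and Case 2 does not apply.} If $a=1$, the broom is gentle. Let $a\geqslant2$, and shift $E_a$ so that $F(E_a)=k$. In the category generated by $E_1,\dots,E_{a-1}$, let $M$ and $U$ represent $\rHom(-,E_a)$ and $DF$. Complete the natural map to a triangle $N\ra M\ra U\ra N[1]$. By Lemma \ref{min} $(b)$, each map $\Hom^*(E_i,M)\ra\Hom^*(E_i,U)$ is surjective.

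By Lemma \ref{kron} $(b)$, the restriction of $M$ to any pair $(E_i,E_j)$ is a sum of two thin modules at different points. So $U$ restricts to one of them and $N$ to the other. By Lemma \ref{recog} $(a)$, the objects $E_1,\dots,E_{a-1}$ generate $\tw\Gamma_{a-1}$, with chain functors given by $U$ and $N$. By Lemma \ref{twisted}, the broom is gentle or a twisted block.

Finally, if $F'$ is given, the broom with head $v$ falls under Case 2. The functor $F'$ vanishes on all other brooms, so it is an extension by zero.
\end{proof}

We next describe how a category is attached to a reachable Kronecker pair. Write $\cD=\langle\cC,\cK\rangle$, where $\cK$ is generated by $(E_1,E_2)$. By Lemma \ref{kron} $(b)$, the shadows of objects of $\cC$ lie in the subcategory generated by the $R_\lambda$. By (\ref{thin}), different points generate orthogonal subcategories. So the gluing bimodule is a direct sum indexed by finitely many points. We call this set of points the {\em support} of the pair.

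The Kronecker algebra has no relations. So the summand at $\lambda$ is determined by a diagram $x,y:U_\lambda\rightrightarrows U'_\lambda$ in the triangulated category $\cC$, where $x,y$ is a homogeneous basis of $\Hom^*(E_1,E_2)$. Choose it with $\lambda=ky$. Then $x$ is invertible, and the summand is determined by
$$F_\lambda=D\rHom(-,U_\lambda)\qquad\text{and}\qquad\eta_\lambda=x^{-1}y\in\End^*(U_\lambda).$$
By Lemma \ref{kron} $(b)$, the functor $F_\lambda$ is minuscule. For reachable $X\in\cC$, it is non-zero on $X$ exactly when $\lambda\in P(X)$, and $\eta_\lambda$ acts as zero on $H^*F_\lambda(X)$.

We will use the following observation several times. Let $(X,Y,E_1,E_2)$ be exceptional with $h(X,Y)=0$ and $P(X)=P(Y)=\{\lambda\}$. Let $Y'$ be obtained by passing $Y$ through the pair. Then, up to shifts,
\begin{equation}\label{new}
\Hom^*(X,Y')\cong\Hom^*(X,R_\lambda)\cong\End^*(R_\lambda).
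\end{equation}
In particular, $(X,Y')$ is a Kronecker pair. The mirror statement holds for $(E_1,E_2,X,Y)$.

\begin{Prop}\label{small}
Let $\cD$ be indecomposable, with a reachable Kronecker pair whose support has at most two points. Then $\cD$ has a connected graph and a functor at one of its vertices. In particular, $\cD$ is standard.
\end{Prop}

\begin{proof}
Choose a homogeneous basis $x,y$ such that the support is contained in $\{u,v\}$, where $u=ky$ and $v=kx$. The degrees of $\eta_u=x^{-1}y$ and $\eta_v=y^{-1}x$ add up to zero. Let $\cC_u$ be the product of the indecomposable factors of $\cC$ on which $F_u\neq0$, and define $\cC_v$ in the same way. Every factor of $\cC$ belongs to one of them, since $\cD$ is indecomposable.

{\em Step 1: the graph.} By Lemma \ref{min} $(c)$, choose a full sequence of $\cC_u$ with $u\in P(X)$ for all members $X$. We claim that $[X]+[Y]$ lies in the radical whenever $h(X,Y)$ is even. For $h(X,Y)=2$ this is Lemma \ref{kron} $(c)$. Let $h(X,Y)=0$. If $h(X,E_1)$ were $2$, the same lemma would give $h(Y,E_1)=0$, which is false. So $P(X)=P(Y)=\{u\}$. By (\ref{new}), the class $[X]+[Y']=[X]+[Y]+[R_u]$ lies in the radical, and the claim follows.

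Hence having even $h$ is an equivalence relation on the members. Take $u$ and the equivalence classes as vertices, and let each member join $u$ to its class. This is a connected graph on $\cC_u$, and $F_u$ is a functor at $u$.

Suppose $\cC_u$ is decomposable. Members of different factors are equivalent, so all members are equivalent, and $P(X)=\{u\}$ for all of them. If $X,Y,Z$ lie in three different factors, pass $Y$ and $Z$ through $(E_1,E_2)$. We get $h(X,Y')=h(X,Z')=2$ and $h(Y',Z')=0$, contrary to Lemma \ref{kron} $(c)$.

So there are two factors. Suppose one contains a Kronecker pair $(X_1,X_2)$, and let $Y$ be a member of the other. On $(X_1,X_2)$, the modules $\Hom^*(-,E_1)$ and $\Hom^*(-,E_2)$ are thin at the same point, since $x$ identifies them up to shift. By (\ref{new}), the module $\Hom^*(-,Y')$ has dimensions $(2,2)$ and is an extension of shifts of these two. This contradicts Lemma \ref{kron} $(b)$. So $\cC_u$ is zero, indecomposable or a twin pair. The same holds for $\cC_v$.

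There are now two possibilities.
\begin{enumerate}[label=(\roman*)]
\item $F_v$ vanishes on $\cC_u$. Then $\cC=\cC_u\times\cC_v$, and we take the disjoint union of the two graphs.
\item Some member $X$ has $P(X)=\{u,v\}$. Then $h(X,Y)=h(E_1,Y)=|P(Y)|$ for every other member $Y$ of a full sequence of $\cC$. So $\cC=\cC_u$ is indecomposable, and the members with two points form one equivalence class. Call this vertex $v$. Then $F_v$ is a functor at $v$. Any two edges $X_1,X_2$ joining $u$ and $v$ in a reachable sequence form a Kronecker pair. By Lemma \ref{kron} $(b)$ for $(X_1,X_2,E_1)$, the functors $F_u$ and $F_v$ are thin on it at different points.
\end{enumerate}
In both cases, regarding $E_1$ and $E_2$ as edges $uv$ gives a connected graph on $\cD$. By Proposition \ref{pointed}, $(\cC,F_u,F_v)$ is standard, where a zero functor corresponds to an empty chain. We fix the decomposition into brooms given by that proposition: at $u$ and at $v$ in case (i), and at $u$ in case (ii).

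{\em Step 2: a degeneration.} For $t\in k$, let $\cD_t$ be glued from $\cC$ and $\cK$ using $t\eta_u$ and $t\eta_v$. Then $\cD_1=\cD$. The category $\cD_0$ is standard: append two elements to each of the chains $u$ and $v$, and pair them in order. We will find a vertex $z$ with the following properties.
\begin{itemize}
\item $\cD_0$ has a chain functor $F_z$ which extends to the whole family $\cD_t$.
\item For $t\neq0$ there are equivalences $\cD_t\simeq\cD$ preserving $F_z$ and the exceptional sequence.
\end{itemize}

Rescaling the arrow $y$ of $\cK$ replaces $(\eta_u,\eta_v)$ by $(t\eta_u,t^{-1}\eta_v)$. So if $\eta_v=0$, we can take $z=v$. Indeed, the summand of the bimodule at $u$ acts as zero on the chain functor $F_v$, which is therefore defined for all $t$. The case $\eta_u=0$ is symmetric.

Suppose that both $\eta_u$ and $\eta_v$ are non-zero. They are not scalars, since they act as zero on reachable objects. By Lemmas \ref{recog} $(c)$, \ref{gamma} and \ref{twisted}, the spaces $\bE(F_u)$ and $\bE(F_v)$ are one-dimensional and spanned by them, and all gentle brooms have blocks of even length. In case (ii) the broom with head $v$ has no tail, since otherwise $F_v$ would be given by the exceptional object $T_1$.

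We claim that some gentle broom has a head $z\notin\{u,v\}$. Suppose not. For a twin pair, $\bE$ lies in degree zero, and for a twisted block it lies in positive degree. Forming a wedge adds the degrees and then adds one. In case (i), it follows that $\eta_u$ has positive degree, unless $\cC_u$ is a single twin pair. But on a twin pair an endomorphism acting as zero is zero. So $\eta_u$ has positive degree, and so has $\eta_v$. In case (ii), let $a\geqslant2$ be the length of the block with head $v$. By Lemma \ref{gamma} $(b)$, the degrees of $\eta_u$ and $\eta_v$ add up to at least $2a-2>0$. In both cases this contradicts the fact that the degrees add up to zero.

Say that the broom with head $z$ is a broom at $u$. Rescale the last $y$-arrow of its block. This is an automorphism of $\cC$ which preserves the exceptional sequence and all chain functors. By Lemmas \ref{gamma} $(b)$ and \ref{recog} $(c)$, it multiplies $\eta_u$ by $t^{\pm1}$. It fixes $\eta_v$, because $F_v$ vanishes on this broom. Together with the rescaling of $\cK$, this gives $\cD_t\simeq\cD$ for all $t\neq0$. We take the chain functor $F_z$ of $\cC$, extended by zero.

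{\em Step 3: semicontinuity.} The $\cD_t$ are the fibres of a dg category over $k[t]$, generated by a relative exceptional sequence with perfect morphism complexes. Mutations are cones of evaluation or coevaluation maps, so they can be performed over $k[t]$ and commute with taking fibres. Hence every reachable object $X_1\in\cD$ lies in a family of exceptional objects $X_t\in\cD_t$, and the $F_z(X_t)$ are the fibres of a perfect complex over $k[t]$.

By Step 2, $\dim F_z(X_t)$ is constant for $t\neq0$. By upper semicontinuity and Lemma \ref{chainmin},
$$\dim F_z(X_1)\leqslant\dim F_z(X_0)\leqslant1.$$
So $F_z$ is a functor at the vertex $z$ on $\cD$, and Proposition \ref{pointed} applies to $\cD$.
\end{proof}

\begin{Prop}\label{large}
Let $\cD$ be indecomposable, and suppose that the support of every reachable Kronecker pair has at least three points. Then $\cD$ is the derived category of a Dynkin quiver, or of a weighted projective line whose weight type is $(2,2,n)$ or is listed in Theorem \ref{main} $(c3)$.
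\end{Prop}

\begin{proof}
Recall that the derived category of a Euclidean tree is that of a weighted projective line \cite{GL}. It contains the Kronecker pair $(\mathcal O,\mathcal O(\vec c))$, for which $\pm[R_\lambda]$ is the null root.

Suppose first that there is no reachable Kronecker pair. We show by induction that $\cD$ is of Dynkin type. Choose a member $E$ whose removal leaves an indecomposable category, and pass it to the end. Then $\cD=\langle\cD',E\rangle$, where $\cD'$ is of Dynkin type.

Let $M\in\cD'$ represent $\rHom(-,E)$. Then $M\neq0$, and its functor is minuscule. If $M$ had two non-zero summands, Lemma \ref{min} $(c)$ applied to the first would give a reachable object with morphisms to both. So $M$ is indecomposable. Choose a slice through $M$ in the Auslander--Reiten quiver of $\cD'$. Together with $E$, it forms a tilting object whose endomorphism algebra is the path algebra of a tree. This tree has no Euclidean subtree, so it is Dynkin.

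Now suppose that there is a reachable Kronecker pair, and write $\cD=\langle\cC,\cK\rangle$ as above. Every reachable Kronecker pair has more than two points, so its morphisms lie in one degree. But then $\End^*(R_\lambda)$ lies in degrees $0$ and $1$. Hence the situation of (\ref{new}), and its mirror image, cannot occur for any reachable sequence.

No reachable $X\in\cC$ has two points. Otherwise, some other member $Y$ of a full sequence of $\cC$ containing $X$ has a point outside $P(X)$, and $h(X,Y)=|P(Y)|$ by Lemma \ref{kron} $(c)$. If this number is two, then $P(X)=P(Y)$ by Lemma \ref{min} $(a)$. If it is one, passing $Y$ through $X$ gives an object with three points. Both are impossible.

By Lemma \ref{min} $(c)$, it follows that $\cC=\prod_\lambda\cC_\lambda$, where $\cC_\lambda$ has a full sequence with $P(X)=\{\lambda\}$ for all members. No two of these members have $h=0$, since (\ref{new}) cannot occur. Suppose two of them form a Kronecker pair $(X_1,X_2)$. Choose members $Y,Z$ belonging to two further points, and pass them through $E_1$. The resulting objects $Y',Z'$ have $h=0$. With respect to $(X_1,X_2)$, both have the same single point as $E_1$. This is the mirror image of (\ref{new}), a contradiction.

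So any two members of $\cC_\lambda$ have $h=1$. By Lemmas \ref{min} $(b)$ and \ref{recog} $(a)$, they are the projectives of a linearly oriented quiver, say with $p_\lambda-1$ vertices, and $U_\lambda$ is a shift of the last one. In particular $\eta_\lambda=0$. Thus $\cD$ is the derived category of the algebra obtained by attaching linear arms to the Kronecker quiver, with one zero relation for each point $\lambda$ of the support. Up to taking the opposite algebra, this is a squid. It is derived equivalent to the weighted projective line with weights $p_\lambda$ \cite{Ri, GL}.

The arms and $E_1$ generate the derived category of a star-shaped tree $T$. Suppose that $T$ properly contains a Euclidean subtree, with null root $\delta$. Apply Lemma \ref{kron} $(b)$ to the Kronecker pair of that subtree. Since $\chi(R_\lambda,R_\mu)=0$ for all its points, $\delta$ lies in the radical of the integral symmetrized Euler form of $T$. But $\delta$ is not orthogonal to a vertex adjacent to the subtree. So $T$ is Dynkin or Euclidean. As it has at least three arms, we obtain the stated weight types.
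\end{proof}

\medskip

{\em Proof of Theorem \ref{main}.}
$(a)\Rightarrow(b)$ is Proposition \ref{tamemod}.

$(b)\Rightarrow(c)$ follows from Propositions \ref{small} and \ref{large}. The types $\mathbb A$ and $\mathbb D$, and the weight types $(2,2,n)$, which correspond to $\widetilde{\mathbb D}$, belong to $(c1)$. They are given by one chain of singletons with no, one or both ends special.

$(c)\Rightarrow(a)$ For $(c2)$ and $(c3)$ see \cite{HR, GK}. The classification of perfect complexes over a skew-gentle algebra reduces, over any field, to the tame matrix problem of a bunch of semichains \cite{BuD}. A grading only shifts the degrees in which the rows of that matrix problem are tied to each other; see \cite{QZZ} for the graded classification. An equivalence induced by a dg bimodule carries the resulting one-parameter families to families of complexes over $A$. $\square$

\medskip

{\em Proof of Corollary \ref{coro}.}
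The standard modules of a quasi-hereditary algebra form a full exceptional sequence, so Theorem \ref{main} applies.

$(a)$ The Grothendieck groups in $(c2)$ and $(c3)$ have rank at most ten.

$(b)$ Non-negativity is well known in $(c2)$ and $(c3)$. In $(c1)$, the proof of the theorem gives an algebra $\Lambda$ as in Section 3. Take orthonormal vectors $e_v$ for the chains and $e_i$ for the singletons. Send an indecomposable projective $Q$ to $\sum_v\chi(F_vQ)e_v$. If $Q$ belongs to a singleton $i$, add $\pm e_i$, with opposite signs for the two projectives of a special singleton. By the definition of $\Lambda$, this takes the symmetrized Euler form to the dot product. So the Euler form is non-negative. The Coxeter transformation is the identity on its radical, and an isometry of the positive definite quotient lattice. Hence its eigenvalues are roots of unity.

$(c)$ The categories in Proposition \ref{large} have the stated form. Otherwise, by Propositions \ref{small} and \ref{pointed}, $\Db A\simeq\tw\Lambda$ is a wedge of twin pairs, twisted blocks and gentle brooms. Suppose there is a twisted block, or a gentle broom with more than one edge. Then the quiver of $\Lambda$ has an oriented cycle of length two, or two parallel arrows, on ordinary vertices. Counting the occurrences of one of these two arrows defines a derivation of degree zero which is not inner. So ${\rm HH}^1(A)\cong{\rm HH}^1(\Lambda)\neq0$.

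Thus all brooms are single edges or twin pairs. Then $\Lambda$ is given by one chain of singletons. After shifting its projectives, it is the incidence algebra of a semichain. $\square$

\medskip

{\em Proof of Corollary \ref{coro2}.}
By Proposition \ref{tamemod}, the subcategory is moderate. Apply Propositions \ref{small} and \ref{large} to its indecomposable factors. $\square$

\end{document}
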